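\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue,urlcolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lettertheo}{Theorem}
\renewcommand{\thelettertheo}{\Alph{lettertheo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\K}{\mathbf K}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ot}{\otimes}
\newcommand{\ti}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
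\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Forest-skein groups along flows]{Forest-skein groups along flows: the Ghys--Margulis alternative fails for homeomorphisms in dimension three and above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Margulis proved, as conjectured by Ghys, that a group of homeomorphisms of the circle either preserves a probability measure or contains a non-abelian free subgroup.
We show that this alternative does not extend to higher dimension.
Every closed 3-manifold, and more generally every closed smooth manifold of dimension at least three with zero Euler characteristic, carries a finitely generated group of homeomorphisms having neither an invariant probability measure nor a non-abelian free subgroup.
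On certain nilmanifolds the action can be made minimal and bi-Lipschitz.

The groups are built from piecewise linear maps, which can be described by the coloured carets of Brothier's forest-skein categories.
We place carets along the orbits of a flow and let their colours vary continuously from one orbit to the next.
The analogous problem for diffeomorphisms is not settled here.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
We first recall the alternative of Ghys and Margulis and the problem of extending it.
We then describe our construction in forest-skein notation and compare it with earlier ones.
The results and the plan of the article come last.
Throughout, a {\it free subgroup} is a non-abelian one and a {\it measure} is a Borel probability measure.

{\bf From linear groups to the circle.}
Tits proved that a finitely generated linear group is virtually solvable or has a free subgroup \cite{Tits72}.
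This fails for groups acting on manifolds.
Thompson's group $F$ is not virtually solvable, has no free subgroup by a theorem of Brin and Squier, and acts smoothly on the circle by a theorem of Ghys and Sergiescu \cite{Brin-Squier85,Ghys-Sergiescu87}.
Ghys proposed a dynamical substitute, which Margulis established: {\it a group of homeomorphisms of the circle preserves a measure or has a free subgroup} \cite{Margulis00}, see also \cite{Ghys01}.
Similar alternatives are now known for dendrites and for locally monotone homeomorphisms of compact subsets of the line \cite{Duchesne-Monod18,Hurtado-Militon19,Malicet-Militon23}.

{\bf The problem in higher dimension.}
Does Margulis' theorem hold for every compact manifold?
For smooth actions a positive answer is a conjecture of Ghys, recorded in Fisher's survey \cite{Fisher11}.
We consider the question in the setting of Margulis' theorem itself, namely for homeomorphisms, and answer it negatively in every dimension $d\geq 3$.

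A counterexample must be a non-amenable group without free subgroups.
Such groups were found by Ol'shanskii and Adian, and later among piecewise projective groups by Monod and by Lodha and Moore \cite{Olshanskii80,Adian82,Monod13,Lodha-Moore16}.
Each of them acts on a Cantor set without invariant measure, simply because it is non-amenable.
The difficulty is to act in this way on a manifold.
For instance, the groups of Monod and Lodha--Moore are defined by actions on the circle, but these actions have a fixed point.
We know of no earlier counterexample on any compact manifold.

\subsection*{Our approach}
{\bf A continuum of colours.}
We use piecewise linear maps with one breakpoint, which can be written as fractions of coloured trees.
An element of $F$ is a fraction of two binary trees.
In \cite{Brothier22} Brothier colours the carets of the trees and ties the colours together by skein relations, in such a way that fractions still form a group.
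One effect is that two trees of the same shape can define a nontrivial element: the fraction $Y_a\circ Y_b^{-1}$ of two single carets records only a change of colour.
We take an interval as the set of colours, so that the fractions are just the increasing piecewise linear homeomorphisms of $[0,1]$.
Then $Y_a\circ Y_b^{-1}$ can be deformed to the identity, and through it to its own mirror image, while the number of carets stays the same.
Nothing of this kind is possible inside $F$.

{\bf Carets along a flow.}
Our generators apply such a fraction on short orbit segments of a flow, with a colour depending continuously on the segment.
They preserve no measure as soon as they have no common fixed point.
On the other hand, mirror symmetry and a Borsuk--Ulam argument force any {\it two} elements of the group to have a common fixed point.
We make the colours locally constant at the places responsible for this fixed point.
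It then reappears on every orbit, with bounded gaps.
Between two such points the two elements are fractions with a bounded number of carets, and we show that all such pairs satisfy one and the same relation, whatever their colours.

{\bf Previous constructions in the literature.}
The closest work is that of Hyde and Lodha and of Matte Bon and Triestino \cite{Hyde-Lodha19,MatteBon-Triestino20}, see also Deroin's almost periodic actions \cite{Deroin13}.
Their groups act piecewise linearly along the orbits of a flow with totally disconnected cross-section.
Hyde and Lodha use a mirror symmetry to give each {\it single} element a fixed point.
Nekrashevych combines mirror symmetry with recurrence to produce torsion \cite{Nekrashevych18}.
However, the groups $\mathsf T(\varphi)$ of \cite{MatteBon-Triestino20} always have free subgroups.
Continuous colours are what allows us to pass from one element to two.

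The relation mentioned above comes from the argument of Brin and Squier, which we run over an arbitrary ordered field.
To reach arbitrary manifolds we use the plugs of Wilson and Schweitzer \cite{Wilson66,Schweitzer74} and a blow-up of orbits in the spirit of Rees and of B\'eguin, Crovisier, J\"ager and Le Roux \cite{Rees81,BCJL09}.
We prove the versions of these tools that we need.

\subsection*{Content of the article}
{\bf Main results and plan.}
Our main result is the following.

\begin{lettertheo}\label{theo:A}
Let $M$ be a closed connected smooth manifold of dimension at least $3$ with zero Euler characteristic, and let $n\geq 2$.
There is a finitely generated torsion-free group $G$ of homeomorphisms of $M$, all isotopic to the identity, such that
\begin{enumerate}
\item $G$ has no free subgroup;
\item $G$ preserves no measure on $M$;
\item any $n$ elements of $G$ have a common fixed point.
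\end{enumerate}
\end{lettertheo}

This covers all closed 3-manifolds, all spheres of odd dimension at least three, and all tori of dimension at least three.
On well-chosen manifolds one can ask for more.

\begin{lettertheo}\label{theo:B}
For every $d\geq 3$ there is a closed Riemannian nilmanifold $M$ of dimension $d$ with the following property.
For each $\eps>0$ there are eight $(1+\eps)$-bi-Lipschitz homeomorphisms of $M$ generating a group that acts minimally, preserves no measure, and has no free subgroup.
\end{lettertheo}

Thus the alternative cannot be rescued by assuming that the action is minimal or that the generators are bi-Lipschitz with constants close to $1$.
Our groups are not groups of diffeomorphisms, and the smooth conjecture of Ghys is left open.
So are the cases of surfaces and of nonzero Euler characteristic.

In Section \ref{sec:colours} we introduce our forest-skein category and prove the uniform relation, Theorem \ref{theo:law}.
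In Section \ref{sec:flows} we place carets along a flow and give criteria for the absence of invariant measures and of free subgroups.
Section \ref{sec:nil} contains the proof of Theorem \ref{theo:B}, which is the shortest route to a counterexample.
In Section \ref{sec:plugs} we construct suitable flows on general manifolds, and in Section \ref{sec:main} we prove Theorem \ref{theo:A}.

\section{A forest-skein category with a continuum of colours}\label{sec:colours}

In this section we define one forest-skein category for each ordered field.
We need real colours for constructing actions and non-archimedean ones for finding relations.

\subsection{The category and its fraction group}
We recall the formalism of \cite{Brothier22}.
A {\it coloured forest} is a finite list of finite ordered rooted binary trees in which every caret carries a colour.
The forest $f\circ g$ is obtained by putting $g$ on top of $f$, and $f\ot g$ by putting $g$ to the right of $f$.
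We write $I$ for the trivial tree and $Y_a$ for the caret of colour $a$.
A {\it skein relation} identifies two trees with the same number of leaves, wherever they occur inside a forest.
The quotient by a set of skein relations is a {\it forest-skein category} $\cF$.
Suppose that $\cF$ is left-cancellative and that any two trees can be grown into a common one (Ore's property).
Then the fractions $t\circ s^{-1}$ of trees with equally many leaves, taken up to growing $t$ and $s$ by the same forest, form a group $\Frac(\cF,1)$.

\begin{definition}
Let $\K$ be an ordered field.
The category $\cF(\K)$ has colour set $\{a\in\K:\ 0<a<1\}$ and skein relations
\begin{equation}\label{eq:skein}
Y_v\circ (Y_{u/v}\ot I)=Y_u\circ (I\ot Y_{(v-u)/(1-u)})\quad\text{ for all } 0<u<v<1.
\end{equation}
\end{definition}

\begin{example}
Relation \eqref{eq:skein} is the classical associativity law of convex combinations.
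Put $a=(\sqrt5-1)/2$ and $b=a^2$.
For $(u,v)=(b,a)$ it reads $Y_a\circ(Y_a\ot I)=Y_b\circ(I\ot Y_b)$.
This is the skein relation of Cleary's group, see \cite{Brothier22,Burillo-Nucinkis-Reeves21}.
\end{example}

{\bf Notation.}
We write $\PL(\K)$ for the group of increasing bijections of $[0,1]\subset\K$ that are affine on each piece of some finite subdivision.

\begin{proposition}\label{prop:fraction}
The category $\cF(\K)$ is left-cancellative, has Ore's property, and has fraction group $\PL(\K)$.
An element is a fraction of two trees with $N$ carets each if and only if it has at most $N$ breakpoints.
\end{proposition}

\begin{proof}
A tree subdivides $[0,1]$ by the rule that a caret of colour $a$ cuts its interval in the ratio $a:1-a$.
Both sides of \eqref{eq:skein} cut at $u$ and $v$, so the subdivision depends only on the class of the tree.
Applying \eqref{eq:skein} repeatedly from left to right turns any tree into a right vine.
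A right vine is determined by its subdivision, and every subdivision comes from one.
Hence the trees of $\cF(\K)$ are the finite subsets of $(0,1)$, and growing a tree means adding points.
Taking unions gives Ore's property.
The forest $f$ can be read from the subdivisions of $t$ and $t\circ f$, which gives left-cancellativity.

To $t\circ s^{-1}$ we assign the map sending the pieces of $s$ affinely, and in order, onto those of $t$.
This is a morphism onto $\PL(\K)$, and it is the identity map only when $t=s$.
One may take for $s$ any finite set containing the breakpoints, whence the last statement.
\end{proof}

{\bf Changes of colour.}
For real $s\in(-1,1)$ consider the fraction $Y_{(1+s)/2}\circ Y_{1/2}^{-1}$.
After rescaling $[0,1]$ to $[-1,1]$ it is the homeomorphism
$$b_s(x)=x+s(1-|x|).$$
It depends continuously on $s$, we have $b_0=\id$, and
\begin{equation}\label{eq:mirror}
b_{-s}(-x)=-b_s(x).
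\end{equation}
When $s\neq 0$, every forward orbit in $(-1,1)$ converges to an endpoint.

\subsection{A relation that does not depend on the colours}
The next proposition is due to Brin and Squier when $\K=\R$ \cite{Brin-Squier85}.
We follow their argument, avoiding the use of completeness.

\begin{proposition}\label{prop:BS}
For every ordered field $\K$ the group $\PL(\K)$ has no free subgroup.
\end{proposition}

\begin{proof}
Suppose that $f,g$ freely generate a subgroup $H$, and let $H''$ be its second derived subgroup.
Call {\it block} the convex hull of an $H$-orbit.
The blocks are $H$-invariant, they partition $[0,1]$, and each block is the convex hull of the orbit of any of its points.

Let $B$ be a block with more than one point.
It has no largest or smallest element, since such an element would be fixed by $H$.
Each $h\in H$ therefore agrees with a unique affine map of $\K$ on a terminal segment of $B$, and likewise on an initial segment.
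This defines two morphisms from $H$ to the affine group of $\K$, which is metabelian.
Hence, for each $w\in H''$, the points of $B$ moved by $w$ lie in an interval $[c,d]\subset B$.
If $B$ contains no breakpoint of $f$ or $g$, then $H$ acts affinely on $B$ and $H''$ acts trivially.
Thus $H''$ acts nontrivially on finitely many blocks only.

Choose a nontrivial $w\in H''$ acting nontrivially on as few blocks as possible.
Let $B$ be one of these blocks and take $[c,d]$ as above.
There is $h\in H$ with $h(c)>d$.
The conjugate $w'=hwh^{-1}$ is trivial on the same blocks as $w$, and inside $B$ the two elements move disjoint nonempty sets of points.
So $[w,w']$ is nontrivial on fewer blocks than $w$, and thus $[w,w']=1$.
As $H$ is free, $w^k=w'^l$ for some nonzero $k,l$.
This is absurd, since a nonzero power of an increasing bijection moves the same points as the bijection itself.
\end{proof}

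\begin{theorem}\label{theo:law}
For each $N\geq 1$ there is a nontrivial reduced word $u_N$ in two letters such that $u_N(f,g)=1$ for all $f,g\in\PL(\R)$ with at most $N$ breakpoints each.
\end{theorem}

\begin{proof}
Suppose not, and list the nontrivial elements $w_1,w_2,\cdots$ of the free group of rank two.
Finitely many nontrivial normal subgroups of this group intersect nontrivially.
So for each $m$ there is a nontrivial word lying in the normal closure of each of $w_1,\cdots,w_m$.
By assumption it is not satisfied by some pair $f_m,g_m$ with at most $N$ breakpoints each.
Therefore $w_i(f_m,g_m)\neq 1$ for all $i\leq m$.

By Proposition \ref{prop:fraction}, all the $f_m$ and $g_m$ are fractions of right vines with $N$ carets, and only the colours depend on $m$.
Let $\K$ be the ultrapower of $\R$ along a non-principal ultrafilter.
The sequences of colours are colours of $\cF(\K)$, and so define $f,g\in\PL(\K)$.
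These maps send the class of a sequence $(x_m)$ to the classes of $(f_m(x_m))$ and $(g_m(x_m))$.
Hence $w_i(f,g)\neq 1$ for every $i$, contradicting Proposition \ref{prop:BS}.
\end{proof}

\section{Coloured carets along a flow}\label{sec:flows}

In this section $\Phi$ is a continuous flow on a compact metrisable space $M$.
We assume that it is {\it free}, meaning that $\Phi_t(m)=m$ implies $t=0$.

\subsection{Elementary homeomorphisms}
Consider a homeomorphism $g$ of $M$ of the form $g(m)=\Phi_{\delta_g(m)}(m)$, where the {\it displacement} $\delta_g:M\to\R$ is continuous.
On the orbit of $m$ it reads
$$g_m:\R\to\R,\quad x\mapsto x+\delta_g(\Phi_x(m)).$$
Let $\PL(\Phi)$ be the set of those $g$ for which every $g_m$ is an increasing piecewise linear homeomorphism, whose number of breakpoints in $[0,1]$ is bounded independently of $m$.
This is a variant of the groups of \cite{MatteBon-Triestino20}.

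Since $g_{\Phi_t(m)}(x)=g_m(x+t)-t$, the number of breakpoints is uniformly bounded on intervals of any given length.
Displacements are bounded too, so $\PL(\Phi)$ is a group, and each $g\mapsto g_m$ is a morphism.
It follows that $\PL(\Phi)$ is torsion-free.
The displacements $t\delta_g$ with $0\leq t\leq 1$ give an isotopy from the identity to $g$.

\begin{definition}
A {\it section of width $\ell$} is a subset $D\subset M$ such that $(p,t)\mapsto\Phi_t(p)$ is a homeomorphism from $D\times(-\ell,\ell)$ onto an open subset of $M$, called its {\it box}.
A {\it colouring} of $D$ is a compactly supported continuous function $s:D\to(-1,1)$.
The associated {\it elementary homeomorphism} is
$$\Phi_{\ell x}(p)\mapsto\Phi_{\ell\, b_{s(p)}(x)}(p)\quad\text{ for } p\in D,\ |x|<1,$$
extended by the identity.
\end{definition}

Its displacement is $\ell s(p)(1-|x|)$ on the box and zero elsewhere, so it is continuous.
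Two visits of an orbit to $D$ are at least $2\ell$ apart.
Hence elementary homeomorphisms belong to $\PL(\Phi)$.
By Whitney's theorem on local sections \cite{Whitney33}, every point of $M$ lies on a section whose box is contained in a prescribed neighbourhood of that point.

\subsection{Two criteria}

\begin{proposition}\label{prop:measure}
A finite family of elementary homeomorphisms without a common fixed point preserves no measure.
\end{proposition}

\begin{proof}
If an elementary homeomorphism moves $\Phi_{\ell x}(p)$, then the iterates of this point converge to $\Phi_{\ell}(p)$ or $\Phi_{-\ell}(p)$.
So its only recurrent points are its fixed points.
By Poincar\'e recurrence, a measure preserved by the family gives full mass to the set of common fixed points, which is empty.
\end{proof}

\begin{definition}
A finite family in $\PL(\Phi)$ is {\it blocked} if there is an open set $O\subset M$, meeting every orbit, such that for each $m\in O$ the family has a common fixed point on the segment $\Phi_{[-1,1]}(m)$.
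\end{definition}

\begin{proposition}\label{prop:blocked}
A blocked pair $f,g\in\PL(\Phi)$ satisfies a nontrivial relation.
\end{proposition}

\begin{proof}
The open sets $\Phi_t(O)$ cover $M$.
By compactness, those with $|t|\leq L$ already do for some $L$.
Hence, for every $m$, the common fixed points of $f_m$ and $g_m$ form a closed subset of $\R$ whose complementary intervals have length at most $2L+2$.
Each of these intervals is invariant.
On it, $f_m$ and $g_m$ have at most $N$ breakpoints, where $N$ depends neither on $m$ nor on the interval.
By Theorem \ref{theo:law} we have $u_N(f_m,g_m)=\id$ for all $m$, that is, $u_N(f,g)=\id$.
\end{proof}

\subsection{The picture on one orbit}
Let $\Gamma_k$ be the free group on the letters $a_{e,i}$ with $e\in\{0,1\}$ and $1\leq i\leq k$.
A {\it colour sequence} is a map $\tau=(\tau_1,\cdots,\tau_k):\Z\to(-1,1)^k$.
It defines an action $\rho_\tau$ of $\Gamma_k$ on $\R$ by
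$$\rho_\tau(a_{e,i})\big(j+\tfrac23x\big)=j+\tfrac23\, b_{\tau_i(j)}(x)\quad\text{ for } j\equiv e \bmod 2,\ |x|\leq 1,$$
all other points being fixed.
The intervals $(j-\frac23,j+\frac23)$ cover $\R$, and those of a given parity are disjoint.
The {\it mirror image} of $\tau$ is $\tau^*(j):=-\tau(-j)$.

\begin{observation}\label{obs:model}
Let $w\in\Gamma_k$ have length at most $L$.
\begin{enumerate}
\item The map $(\tau,x)\mapsto\rho_\tau(w)(x)$ is continuous for the product topology.
\item For $|x|\leq 1$, the point $\rho_\tau(w)(x)$ depends only on the $\tau(j)$ with $|j|\leq L+1$.
\item We have $\rho_{\tau^*}(w)(-x)=-\rho_\tau(w)(x)$.
\item If $\tau(j)\neq 0$ for all $j$, then $\rho_\tau(\Gamma_k)$ has no global fixed point.
\end{enumerate}
\end{observation}

Indeed, items 1 and 4 are immediate, item 2 holds because a letter moves points by less than $2/3$, and item 3 follows from \eqref{eq:mirror}.

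\section{Minimal Lipschitz examples}\label{sec:nil}

We prove Theorem \ref{theo:B}.
We write $\T=\R/\Z$ and fix $d\geq 3$.

\subsection{A flow with a mirror symmetry}
Choose $\alpha\in\R^{d-2}$ such that $1,\alpha_1,\cdots,\alpha_{d-2}$ are rationally independent.
On the torus $X=\T^{d-2}\times\T$ consider the maps
$$\varphi(\xi,y)=(\xi+\alpha,\ y+\xi_1+\alpha_1/2)\quad\text{ and }\quad\sigma(\xi,y)=(-\xi,\ y+1/2).$$
A direct computation gives $\sigma^2=\id$, $\sigma\varphi\sigma=\varphi^{-1}$, and
$$\varphi^j(\xi,y)=(\xi+j\alpha,\ y+j\xi_1+j^2\alpha_1/2).$$
By Weyl's equidistribution theorem every orbit of $\varphi^2$ is dense.

Let $M$ be the quotient of $X\times\R$ by $(p,x+2)\sim(\varphi^2(p),x)$.
It is a nilmanifold of dimension $d$, on which we fix any Riemannian metric.
The flow $\Phi_t[p,x]=[p,x+t]$ is smooth, free and minimal.
The formula $\sigma[p,x]=[\sigma(p),-x]$ defines an involution of $M$.

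\begin{lemma}\label{lem:BU}
Every continuous map $J:M\to\R^2$ with $J\circ\sigma=-J$ has a zero.
\end{lemma}

\begin{proof}
Suppose that $J$ does not vanish.
The involution $\sigma$ acts on the loop $y\mapsto[(0,y),0]$ as a half-turn.
So $J$ has odd winding number along this loop.
Let $e_y\in H_1(M;\Z)$ be its class, and let $e_1$ be the class of the loop of $X\times\{0\}$ in the direction $\xi_1$.
In $M$, a loop of $X\times\{0\}$ is freely homotopic to its image under $\varphi^2$.
This gives $e_1=e_1+2e_y$.
Thus $2e_y=0$ and the winding number is zero, a contradiction.
\end{proof}

\subsection{Choice of the colours}
Fix $0<\eta<1/2$ and put $\omega(s)=\sgn(s)\big((1+|s|)^{1/\sqrt2}-1\big)$.
Define $c:\T\to(-1,1)^4\setminus\{0\}$ by
$$c(y)=(s_1,s_2,\omega(s_1),\omega(s_2)),\quad\text{ where } (s_1,s_2)=\eta(\cos2\pi y,\sin2\pi y).$$
The last two coordinates will serve only for minimality.

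Call a continuous map $f:\T\to\T$ {\it admissible} if $f(y+1/2)=f(y)+1/2$.
Given such an $f$, each $p\in X$ has a colour sequence
$$\tau^p(j)=c\big(f(y_j(p))\big),$$
where $y_j(p)$ is the last coordinate of $\varphi^j(p)$.
For $e=0,1$ the set $\{[p,e]:\ p\in X\}$ is a section of width $2/3$, with four colourings $[p,e]\mapsto\tau^p_i(e)$.
The eight associated elementary homeomorphisms define a morphism $\Gamma_4\to\PL(\Phi)$, $w\mapsto w^f$, and
$$w^f[p,x]=[p,\rho_{\tau^p}(w)(x)].$$

\begin{proposition}\label{prop:pair}
If $f$ is admissible and $v,w\in\Gamma_4$, then $v^f$ and $w^f$ have a common fixed point.
\end{proposition}

\begin{proof}
We have $c(y+1/2)=-c(y)$ and $\varphi^j\sigma=\sigma\varphi^{-j}$.
Hence $\tau^{\sigma(p)}=(\tau^p)^*$.
By item 3 of Observation \ref{obs:model}, the displacements of $v^f$ and $w^f$ change sign under $\sigma$.
They have a common zero by Lemma \ref{lem:BU}.
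\end{proof}

\begin{proposition}\label{prop:staircase}
There is a $3$-Lipschitz admissible map $f$ such that the pair $v^f,w^f$ is blocked for all $v,w\in\Gamma_4$.
\end{proposition}

\begin{proof}
List all pairs as $(v_k,w_k)$ for $k\geq 1$, and let $L_k$ bound the lengths of $v_k$ and $w_k$.
Starting from $f_0=\id$ and $A_0=\emptyset$, we construct admissible maps $f_k$ and finite sets $A_k\subset\T$.

By Proposition \ref{prop:pair} the elements $v_k^{f_{k-1}},w_k^{f_{k-1}}$ fix some point $[p_k,x_k]$, and we may take $|x_k|\leq 1$.
Let $A_k$ be a finite set, invariant under the half-turn, that contains $A_{k-1}$ and the points
$$f_{k-1}(y_j(p_k))\quad\text{ for } |j|\leq L_k+1.$$
For small $r>0$, let $\psi_k:\T\to\T$ be the monotone map that collapses $[a-r,a+r]$ to $a$ for each $a\in A_k$ and is affine on the remaining arcs.
It is admissible.
We take $r$ so small that $\psi_k$ is $(1+2^{-k})$-Lipschitz and moves points by at most $2^{-k}$.
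Put $f_k=\psi_k\circ f_{k-1}$.

The maps $f_k$ converge uniformly to an admissible map $f$.
It is $3$-Lipschitz because $\prod_k(1+2^{-k})<3$.
For $|j|\leq L_k+1$, the map $f_k$ is constant near $y_j(p_k)$, with value $f_{k-1}(y_j(p_k))\in A_k$.
The same holds for $f$, since all later $\psi_l$ fix $A_k$ pointwise.
By item 2 of Observation \ref{obs:model}, the elements $v_k^f,w_k^f$ fix $[p,x_k]$ for every $p$ in an open neighbourhood $V$ of $p_k$.
The open set $\{[p,x]:\ p\in V,\ |x-x_k|<1\}$ meets every orbit, as $\Phi$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:B}]
Take $f$ as in Proposition \ref{prop:staircase} and let $G=\{w^f:\ w\in\Gamma_4\}$.
It has no free subgroup by Proposition \ref{prop:blocked}.
It preserves no measure by Proposition \ref{prop:measure} and item 4 of Observation \ref{obs:model}.

{\it Lipschitz constants.}
The displacement of each generator has supremum norm and Lipschitz constant $O(\eta)$.
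Since $\Phi$ is smooth, the generators are $(1+O(\eta))$-bi-Lipschitz as $\eta\to 0$.

{\it Minimality.}
Consider an interval $(j-\frac23,j+\frac23)$ on some orbit, rescaled to $(-1,1)$.
Two of the generators act on it as $b_s$ and $b_{\omega(s)}$ with $s\neq 0$.
By \eqref{eq:mirror} we may assume that $s>0$.
On $(-1,0)$ these two maps are dilations about $-1$, with ratios $1+s$ and $(1+s)^{1/\sqrt2}$.
These ratios generate a dense subgroup of $\R_{>0}$.
By applying negative powers before positive ones we can move any point of $(-1,0)$ arbitrarily close to any other.
Moreover, a power of $b_s$ sends any point of $(-1,1)$ into $(-1,0)$.
So a closed $G$-invariant set meeting our interval contains it.
Consecutive intervals overlap, and thus the set contains a whole orbit of $\Phi$.
It is therefore equal to $M$.
\end{proof}

\section{Flows on general manifolds}\label{sec:plugs}

Let $M$ be as in Theorem \ref{theo:A} and let $d$ be its dimension.
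We no longer have a global mirror symmetry, and will rely on the mirror symmetry of an irrational rotation.
In this section we build a flow on $M$ all of whose orbits accumulate on Denjoy minimal sets.
We then blow it up so that certain discontinuous colourings become continuous.

\subsection{A model flow}
Fix an irrational number $\alpha$ and put $Q=1/2+\Z\alpha\subset\T$.
Denjoy's construction \cite{Denjoy32} gives a circle $S$, an orientation-preserving homeomorphism $h$ of $S$, and a continuous monotone map $q:S\to\T$ of degree one with $q\circ h=q+\alpha$.
The fibre $q^{-1}(a)$ is a nondegenerate arc when $a\in Q$ and a point otherwise.
Let $J_k$ be the interior of $q^{-1}(1/2+k\alpha)$, so that $h(J_k)=J_{k+1}$.
The Cantor set $C=S\setminus\bigcup_kJ_k$ is contained in the closure of every orbit of $h^2$.
It contains the point $\theta_0:=q^{-1}(0)$.

Let $\cT$ be the quotient of $S\times\R$ by $(\theta,x+2)\sim(h^2(\theta),x)$, with its flow $\Psi_t[\theta,x]=[\theta,x+t]$.
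Using the straight-line isotopy from the identity to a lift of $h^2$, we identify $\cT$ with a flat torus in such a way that the orbits of $\Psi$ are uniformly Lipschitz curves.
We use the following sets.
\begin{itemize}
\item $\Lambda\subset\cT$ is the image of $C\times\R$. It lies in every orbit closure.
\item $K_0\supset\Lambda$ is the image of $(S\setminus\bigcup_{k\text{ even}}J_k)\times\R$. It is compact and invariant, has nonempty interior, and is not all of $\cT$.
\item $\Delta$ is the closed unit ball of $\R^{d-3}$, which is a point if $d=3$.
\item $B=\cT\times\R^{d-3}$, with $\Psi$ acting on the first factor, and $K=K_0\times\Delta$.
\item $W\subset B$ is the product of $2\Delta$ with the complement in $\cT$ of a small open disc whose closure misses $K_0$.
\end{itemize}

Choose bounded Lipschitz functions $\beta,v$ on $E:=B\times\R$, whose points we write $(b,z)$, such that
\begin{enumerate}
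\item $\beta=0$ and $v=1$ outside a compact subset of the interior of $W\times[-1,3]$;
\item $\beta(b,2-z)=-\beta(b,z)$ and $v(b,2-z)=v(b,z)$;
\item $v\geq 0$, and $v$ vanishes exactly on $K\times\{0,2\}$;
\item $\beta=1$ on an open neighbourhood $U\subset W\times(-1,1)$ of $Z:=K\times\{0\}$.
\end{enumerate}
The {\it plug flow} on $E$ sends $(b,z(0))$ to $(\Psi_{s(t)}(b),z(t))$, where $s(0)=0$ and
$$s'=\beta(\Psi_s(b),z),\qquad z'=v(\Psi_s(b),z).$$
The right-hand sides are uniformly Lipschitz in $(s,z)$ and continuous in $b$, so this is a continuous flow.
The {\it model flow} is defined in the same way with $s'=1$.
The two flows agree inside $U$ and restrict to $\Psi$ on the invariant set $Z$.
The reflection $z\mapsto 2-z$ reverses the plug flow.

\subsection{Inserting plugs}

\begin{proposition}\label{prop:plug}
There are a free continuous flow $\Theta$ on $M$ and finitely many disjoint open copies of $U$ in $M$ such that
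\begin{enumerate}
\item inside each copy, $\Theta$ agrees with the model flow or with its time reversal;
\item every orbit closure contains $\Lambda\times\{y\}\times\{0\}$ in some copy and for some $y\in\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since its Euler characteristic is zero, $M$ has a smooth flow $\Theta^0$ without fixed points.

{\it Transversals.}
There are finitely many disjoint closed transverse discs whose union meets every orbit.
Indeed, by compactness this holds without disjointness, and we treat the discs one at a time.
An orbit meets the discs already treated at a discrete set of times.
So we can cover the next disc by finitely many small discs and push these along the flow, by distinct small times, off the earlier ones.

{\it Insertion.}
Surround the discs by disjoint flow boxes.
A torus with a hole is a disc with two bands, and it embeds in $\R^3$ transversally to the vertical lines by letting one band pass over the other.
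Taking a product with $2\Delta$, we embed $W$ transversally in each flow box.
The vertical projection of $K$ has nonempty interior.
After composing with a diffeomorphism of the base of the box, we may assume that it contains the given disc.
Now slow down $\Theta^0$ by a constant factor, so that the maps $(b,z)\mapsto\Theta^0_z(b)$ are disjoint embeddings of $W\times[-1,3]$.
We call their images {\it plugs}.
Every orbit of $\Theta^0$ meets $K\times\{0\}$ in some plug.
Let $\Theta$ be obtained by replacing $\Theta^0$ with the plug flow inside each plug.
Each plug provides two copies of $U$, namely $U$ and its reflection, and item 1 holds.

{\it Orbit closures.}
Suppose that a nonempty closed invariant set $R$ misses $K\times\{0,2\}$ in every plug.
Then $v$ is bounded away from $0$ on the part of $R$ inside the plugs.
So an orbit in $R$ that meets a plug enters it at a point $(b,-1)$ and later leaves through the top.
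By the reflection symmetry it leaves at $(b,3)$, as the orbit of $\Theta^0$ does.
Moreover $b\notin K$, since otherwise the orbit would remain over $K$ and would meet $K\times\{0\}$.
Thus an orbit in $R$ coincides, outside the plugs, with a full orbit of $\Theta^0$ that never enters a plug over $K$.
There is no such orbit.

Hence every orbit closure meets a copy of $Z$, and item 2 follows.
In particular no orbit is compact, so $\Theta$ is free.
\end{proof}

\subsection{Blowing up}\label{sec:blowup}
Fix a continuous function $\lambda:S\setminus\{\theta_0\}\to[0,1]$.
It may oscillate arbitrarily near $\theta_0$.

{\bf A multivalued function.}
For $(\theta,y)\in S\times\R^{d-3}$ put $r=\dist(\theta,\theta_0)+\dist(y,\Delta)$.
The set $\{r>0,\ \dist(y,\Delta)\leq\dist(\theta,\theta_0)\}$ is closed in $\{r>0\}$.
By Tietze's theorem, there is a continuous $\bar\lambda:\{r>0\}\to[0,1]$ equal to $\lambda(\theta)$ on this set.
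Define $H(\theta,y,z)$ for $z\in\R$ as follows.
\begin{itemize}
\item If $r>0$, then $H$ equals $0$ for $z\leq-2r$, equals $\bar\lambda(\theta,y)$ for $|z|\leq r$, equals $1$ for $z\geq 2r$, and is affine in $z$ on the two remaining intervals.
\item If $r=0$, then $H$ equals $0$ for $z<0$, equals $1$ for $z>0$, and takes every value of $[0,1]$ at $z=0$.
\end{itemize}
Away from $\{r=0,\ z=0\}$ this is a continuous function, so its graph is closed.
It is nondecreasing in $z$.
Moreover,
\begin{equation}\label{eq:H}
H(\theta,y,z)=\lambda(\theta)\ \text{ on a neighbourhood of } (S\setminus\{\theta_0\})\times\Delta\times\{0\}.
\end{equation}

{\bf The blown-up space.}
Let $\wh E$ be the infinite cyclic cover of $E$ with coordinates $(\theta,x,y,z)\in S\times\R\times\R^{d-3}\times\R$.
For each $j\in\Z$, the model orbit of $p=(\theta,x,y,z)$ meets $\{x=j\}$ exactly once, at a point $(\theta,j,y,z_j)$.
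We put $p_j=(h^j(\theta),y,z_j)$.
A generator of the deck group shifts the sequence $(p_j)$ by two.
Let $\ti E$ be the quotient by the deck group of the closed set
$$\{(p,u)\in\wh E\times[0,1]^\Z:\ u_j\in H(p_j)\text{ for all } j\}.$$
The model flow lifts to $\ti E$ by moving $p$ and keeping $u$.
The projection $\pi:\ti E\to E$ is proper, onto and equivariant.

If $H(p_j)$ is not a single value, then $h^j(\theta)=\theta_0$, $y\in\Delta$ and $z_j=0$.
Then $p$ lies over $Z$, we have $z=0$, and $j$ is determined by $\theta$.
In particular, $\pi$ is a homeomorphism over $E\setminus Z$.

\begin{lemma}\label{lem:blowup}
There is a homeomorphism $\kappa:\ti E\to E$ that agrees with $\pi$ outside the preimage of a compact subset of $U$.
\end{lemma}

\begin{proof}
The function
$$\Omega(p,u)=\sum_{j\in\Z}2^{-|x-j|}u_j$$
is continuous, descends to $\ti E$, and takes values in $[0,4]$.
Choose a $C$-Lipschitz function $\zeta:E\to[0,1]$ that is compactly supported in $U$ and positive on $Z$, and choose $\eps>0$ with $4\eps C<1$.
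Writing $\pi(p,u)=(b,z)$, we put
$$\kappa(p,u)=\big(b,\ z+\eps\,\zeta(b,z)\,\Omega(p,u)\big).$$
This map is continuous and proper, so it suffices to prove that it is bijective over each line $\{b\}\times\R$.

The model flow maps vertical lines increasingly onto vertical lines.
So each $u_j$, and thus $\Omega$, is nondecreasing in $z$.
If two points lie over $z<z'$, the last coordinates of their images therefore differ by at least $(1-4\eps C)(z'-z)>0$.
These last coordinates equal $z$ when $|z|$ is large.
All the $u_j$ are continuous functions of $z$, except possibly one, which jumps from $0$ to $1$ at $z=0$.
In that case $b\in K$ and the fibre of $\pi$ over $(b,0)$ is parametrised by this $u_j\in[0,1]$.
Since $\zeta(b,0)>0$, the fibre is mapped bijectively onto the interval skipped by the jump.
\end{proof}

Now take the flow $\Theta$ of Proposition \ref{prop:plug} and replace each copy of $U$ in $M$ by $\pi^{-1}(U)$, glued along $U\setminus Z$.
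The resulting space $\ti M$ is homeomorphic to $M$ by Lemma \ref{lem:blowup}.
The flow $\Theta$ and the lifted model flow (or its time reversal) agree on the overlaps.
They define a continuous flow $\Phi$ on $\ti M$ which has $\Theta$ as a factor.
In particular, $\Phi$ is free.
We write $\ti Z=\pi^{-1}(Z)$, a compact invariant set of which $\ti M$ contains finitely many copies.

\section{Proof of the main theorem}\label{sec:main}

Fix $n\geq 2$ and let $\Sigma\subset\R^{n+1}$ be the sphere of radius $1/2$ centred at $0$.
We keep the notation of Section \ref{sec:plugs}.

\subsection{Colours over a rotation}
We look for a colouring of the circle that provides a fixed point to every $n$-tuple of words.
It will be discontinuous at $0$, which is the reason for the blow-up.

\begin{proposition}\label{prop:gamma}
There are a set $Q_0\subset Q$, accumulating only at $0$, and a locally constant map $\gamma:\T\setminus(Q_0\cup\{0\})\to\Sigma$ with the following property.
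For all $w_1,\cdots,w_n\in\Gamma_{n+1}$ there is $a\in\T\setminus(Q\cup\Z\alpha)$ such that the colour sequence $\tau(j)=\gamma(a+j\alpha)$ satisfies
$$\rho_\tau(w_1)(0)=\cdots=\rho_\tau(w_n)(0)=0.$$
\end{proposition}

\begin{proof}
List the $n$-tuples of $\Gamma_{n+1}$, and let $L_k$ bound the lengths of the words in the $k$th one.
We construct odd step functions $\gamma_k$ on $\T$ with values in $\Sigma$, each having finitely many cut points, all in $Q\cup\{0\}$.
Let $\gamma_0$ be constant on $(0,1/2)$, with the opposite value on $(-1/2,0)$.

Suppose that $\gamma_{k-1}$ and points $a_l\notin Q\cup\Z\alpha$ for $l<k$ have been chosen.
Let $w_1,\cdots,w_n$ be the $k$th tuple.
For $t\in\Sigma$ define
$$\tau^t(0)=t\quad\text{ and }\quad\tau^t(j)=\gamma_{k-1}(j\alpha)\ \text{ for } j\neq 0.$$
As $\gamma_{k-1}$ is odd, we have $(\tau^t)^*=\tau^{-t}$.
By Observation \ref{obs:model} the map
$$\Sigma\to\R^n,\quad t\mapsto\big(\rho_{\tau^t}(w_1)(0),\cdots,\rho_{\tau^t}(w_n)(0)\big)$$
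is continuous and odd.
By the Borsuk--Ulam theorem it vanishes at some $t_k$.

Choose $0<\eps_k<1/(k+2)$ so small that the arc $V_k=(-\eps_k,\eps_k)$ satisfies:
\begin{enumerate}
\item for $0<|j|\leq L_k+1$, the arc $V_k+j\alpha$ is disjoint from $V_k$ and contains no cut point of $\gamma_{k-1}$;
\item $V_k$ contains no point $a_l+j\alpha$ with $l<k$ and $|j|\leq L_l+1$.
\end{enumerate}
Take an open arc $A_k\subset(0,\eps_k)$ with endpoints in $Q$, and a point $a_k\in A_k\setminus(Q\cup\Z\alpha)$.
Let $\gamma_k$ be equal to $t_k$ on $A_k$, to $-t_k$ on $-A_k$, and to $\gamma_{k-1}$ elsewhere.

The sequence $(\gamma_k)$ is eventually constant outside any neighbourhood of $0$.
Let $\gamma$ be its limit, and let $Q_0$ consist of $1/2$ and the endpoints of all the arcs $\pm A_k$.
Conditions 1 and 2 give
$$\gamma(a_k+j\alpha)=\gamma_k(a_k+j\alpha)=\tau^{t_k}(j)\quad\text{ for } |j|\leq L_k+1.$$
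We conclude by item 2 of Observation \ref{obs:model}.
\end{proof}

\subsection{The group}
Fix a continuous surjection $P=(P_1,\cdots,P_{n+1}):[0,1]\to\Sigma$.
We define $\lambda:S\setminus\{\theta_0\}\to[0,1]$ as follows.
On the $q$-preimage of each component of $\T\setminus(Q_0\cup\{0\})$, it is a constant sent by $P$ to the value of $\gamma$ on that component.
On each arc $q^{-1}(a)$ with $a\in Q_0$ we interpolate continuously.
Let $\ti M$ and $\Phi$ be the manifold and the flow obtained from $\lambda$ in Section \ref{sec:blowup}.

{\bf Generators near $\ti Z$.}
Let $U'$ be an open neighbourhood of $Z$ whose model orbit segments of radius $1$ lie in $U$.
Let $\zeta_1:E\to[0,1]$ be continuous, compactly supported in $U'$, and equal to $1$ near $Z$.
For $e=0,1$ let $D_e$ be the set of points $(p,u)$ of $\pi^{-1}(U')$ whose coordinate $x$ is an integer congruent to $e$ modulo $2$.
It is a section of width $2/3$, and it has the colourings
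$$(p,u)\mapsto\zeta_1(p)\,P_i(u_x)\quad\text{ for } 1\leq i\leq n+1.$$
They define $2n+2$ elementary homeomorphisms, which we name after the letters $a_{e,i}$.
We take one such family in each copy of $\pi^{-1}(U)$ in $\ti M$.
In a time-reversed copy we use the time of the model flow; the maps remain elementary for $\Phi$ by \eqref{eq:mirror}.

On the orbit of $(p,u)\in\ti Z$ the family acts through $\rho_\tau$, where $\tau(j)=P(u_j)\neq 0$.
So it has no common fixed point in $\ti Z$.

{\bf The remaining generators.}
The common fixed points of all these families form a compact set $R$ that misses every copy of $\ti Z$.
Each point of $R$ is moved by an elementary homeomorphism, of width at most $2/3$, which is the identity near all copies of $\ti Z$.
By compactness we can select finitely many of those so that each point of $R$ is moved by one of them.

Let $G\subset\PL(\Phi)$ be generated by the above families and by these additional elements.

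\begin{proposition}\label{prop:allblocked}
Any $n$ elements of $G$ form a blocked family.
\end{proposition}

\begin{proof}
Write $g_1,\cdots,g_n\in G$ as words of length at most $L$ in the generators.
Let $O$ be the interior of the set of $m\in\ti M$ such that the $g_i$ have a common fixed point on $\Phi_{[-1,1]}(m)$.
We must show that $O$ meets every orbit.

Fix a copy of $\pi^{-1}(U)$.
Deleting all letters that do not belong to its family leaves words $w_1,\cdots,w_n\in\Gamma_{n+1}$.
Let $a$ and $\tau$ be given by Proposition \ref{prop:gamma} for these words, and put $\theta=q^{-1}(a)$.
For $y\in\Delta$ consider the point $p=(\theta,0,y,0)$, which lies over $\Lambda\times\{y\}\times\{0\}$.

{\bf Claim: The point $p$ has a single lift $\ti p$ to $\ti M$, and $\ti p\in O$.}

We have $p_j=(h^j(\theta),y,0)$ and $q(h^j(\theta))=a+j\alpha\notin Q\cup\{0\}$.
By \eqref{eq:H} and the definition of $\lambda$, the function $H$ is single-valued and constant near $p_j$, and $P(H(p_j))=\tau(j)$.
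This shows that the lift is unique.
It also shows that every $m=(p',u')\in D_0$ close enough to $\ti p$ satisfies
$$P(u'_j)=\tau(j)\quad\text{ for } |j|\leq L+1.$$
Since $\ti Z$ is invariant, for such $m$ the segment $\Phi_{[-L-1,L+1]}(m)$ stays in a neighbourhood of $\ti Z$ on which $\zeta_1=1$ and all deleted letters act trivially.
So the displacement of $g_i$ at $m$, in the time of the model flow, is $\rho_\tau(w_i)(0)=0$.
The $g_i$ thus fix a neighbourhood of $\ti p$ in the section $D_0$, and the claim follows.

Now consider an orbit closure in $\ti M$.
Its image in $M$ is an orbit closure of $\Theta$.
By Proposition \ref{prop:plug}, this image contains the point $p$ for some copy of $U$ and some $y\in\Delta$.
So the orbit closure contains $\ti p\in O$.
As $O$ is open, it meets the orbit itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:A}]
Identify $\ti M$ with $M$ by Lemma \ref{lem:blowup}.
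The group $G$ is finitely generated.
As a subgroup of $\PL(\Phi)$, it is torsion-free and its elements are isotopic to the identity.
Its generators are elementary and have no common fixed point, so it preserves no measure by Proposition \ref{prop:measure}.
By Proposition \ref{prop:allblocked}, any $n$ elements have a common fixed point and every pair is blocked.
Hence $G$ has no free subgroup by Proposition \ref{prop:blocked}.
\end{proof}

\subsection{Limits of the method}
Theorem \ref{theo:law} depends on the carets being affine, and our generators have corners along the orbits.
The smoothing of Ghys and Sergiescu is designed for dyadic maps and does not apply to colours that vary continuously.
We also use a flow with neither fixed points nor periodic orbits, and enough room transverse to it for the colours to vary.
This leaves the smooth conjecture of Ghys untouched, together with the following question.

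\begin{question}
Does every group of homeomorphisms of a closed surface preserve a measure or contain a free subgroup?
What happens for closed manifolds of higher dimension with nonzero Euler characteristic?
\end{question}

\begin{thebibliography}{BCJL09}

\bibitem[Adi82]{Adian82}
S.~I. Adian, \emph{Random walks on free periodic groups}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1139--1149.

\bibitem[BCJL09]{BCJL09}
F.~B\'eguin, S.~Crovisier, T.~J\"ager, and F.~Le~Roux, \emph{Denjoy constructions for fibered homeomorphisms of the torus}, Trans. Amer. Math. Soc. \textbf{361} (2009), 5851--5883.

\bibitem[BS85]{Brin-Squier85}
M.~G. Brin and C.~C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. \textbf{79} (1985), 485--498.

\bibitem[Bro22]{Brothier22}
A.~Brothier, \emph{Forest-skein groups I: between Vaughan Jones' subfactors and Richard Thompson's groups}, arXiv:2207.03100.

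\bibitem[BNR21]{Burillo-Nucinkis-Reeves21}
J.~Burillo, B.~Nucinkis, and L.~Reeves, \emph{An irrational-slope Thompson's group}, Publ. Mat. \textbf{65} (2021), 809--839.

\bibitem[Den32]{Denjoy32}
A.~Denjoy, \emph{Sur les courbes d\'efinies par les \'equations diff\'erentielles \`a la surface du tore}, J. Math. Pures Appl. \textbf{11} (1932), 333--375.

\bibitem[Der13]{Deroin13}
B.~Deroin, \emph{Almost-periodic actions on the real line}, Enseign. Math. \textbf{59} (2013), 183--194.

\bibitem[DM18]{Duchesne-Monod18}
B.~Duchesne and N.~Monod, \emph{Group actions on dendrites and curves}, Ann. Inst. Fourier \textbf{68} (2018), 2277--2309.

\bibitem[Fis11]{Fisher11}
D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 72--157.

\bibitem[Ghy01]{Ghys01}
\'E.~Ghys, \emph{Groups acting on the circle}, Enseign. Math. \textbf{47} (2001), 329--407.

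\bibitem[GS87]{Ghys-Sergiescu87}
\'E.~Ghys and V.~Sergiescu, \emph{Sur un groupe remarquable de diff\'eomorphismes du cercle}, Comment. Math. Helv. \textbf{62} (1987), 185--239.

\bibitem[HM19]{Hurtado-Militon19}
S.~Hurtado and E.~Militon, \emph{Distortion and Tits alternative in smooth mapping class groups}, Trans. Amer. Math. Soc. \textbf{371} (2019), 8587--8623.

\bibitem[HL19]{Hyde-Lodha19}
J.~Hyde and Y.~Lodha, \emph{Finitely generated infinite simple groups of homeomorphisms of the real line}, Invent. Math. \textbf{218} (2019), 83--112.

\bibitem[LM16]{Lodha-Moore16}
Y.~Lodha and J.~T. Moore, \emph{A nonamenable finitely presented group of piecewise projective homeomorphisms}, Groups Geom. Dyn. \textbf{10} (2016), 177--200.

\bibitem[MM23]{Malicet-Militon23}
D.~Malicet and E.~Militon, \emph{Random actions of homeomorphisms of Cantor sets embedded in a line and Tits alternative}, preprint, 2023.

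\bibitem[Mar00]{Margulis00}
G.~Margulis, \emph{Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 669--674.

\bibitem[MT20]{MatteBon-Triestino20}
N.~Matte~Bon and M.~Triestino, \emph{Groups of piecewise linear homeomorphisms of flows}, Compos. Math. \textbf{156} (2020), 1595--1622.

\bibitem[Mon13]{Monod13}
N.~Monod, \emph{Groups of piecewise projective homeomorphisms}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 4524--4527.

\bibitem[Nek18]{Nekrashevych18}
V.~Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. \textbf{187} (2018), 667--719.

\bibitem[Ols80]{Olshanskii80}
A.~Yu. Ol'shanskii, \emph{On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk \textbf{35} (1980), no.~4, 199--200.

\bibitem[Ree81]{Rees81}
M.~Rees, \emph{A minimal positive entropy homeomorphism of the 2-torus}, J. London Math. Soc. \textbf{23} (1981), 537--550.

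\bibitem[Sch74]{Schweitzer74}
P.~A. Schweitzer, \emph{Counterexamples to the Seifert conjecture and opening closed leaves of foliations}, Ann. of Math. \textbf{100} (1974), 386--400.

\bibitem[Tit72]{Tits72}
J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972), 250--270.

\bibitem[Whi33]{Whitney33}
H.~Whitney, \emph{Regular families of curves}, Ann. of Math. \textbf{34} (1933), 244--270.

\bibitem[Wil66]{Wilson66}
F.~W. Wilson, Jr., \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. \textbf{84} (1966), 529--536.

\end{thebibliography}

\end{document}
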